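\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\title[Cubic fourfolds of discriminant 32]{Rational cubic fourfolds of discriminant 32 \\ and quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

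\begin{document}

\begin{abstract}
A generic cubic fourfold of discriminant $32$ is birational to a fibration in quartic del Pezzo surfaces over the plane. We prove this, and show that a rational section of the fibration forces the fourfold to be rational. The result is a new infinite family of codimension-two loci of rational cubic fourfolds, dense in the divisor $\cC_{32}$.
\end{abstract}

\maketitle

Let $\cC$ be the moduli space of smooth complex cubic fourfolds $X$. Write $h$ for the hyperplane class and $A(X)=H^4(X,\bZ)\cap H^{2,2}(X)$. The divisor $\cC_d\subset\cC$ consists of those $X$ for which $h^2$ lies in a primitive rank-two sublattice of $A(X)$ of discriminant $d$ \cite{Has00}. The rational cubic fourfolds in the literature fall into three groups:
\begin{itemize}
\item The members of $\cC_{14}$ \cite{BD,BRS} and of $\cC_{26}$, $\cC_{38}$, $\cC_{42}$ \cite{RS19,RS23}.
\item Infinite unions of codimension-two loci that are dense in $\cC_8$ (Hassett \cite{Has99}), in $\cC_{18}$ (Addington, Hassett, Tschinkel and V\'arilly-Alvarado \cite{AHTV}), and in $\cC_{24}$ (Hassett \cite{Has24}). Singh \cite{Singh} has recently extended the first of these to all members of $\cC_8$ with an associated K3 surface.
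\item Sporadic further loci, such as those of Fan and Lai in $\cC_{20}$ \cite{FL}.
\end{itemize}
In the other direction, a very general cubic fourfold is irrational \cite{KKPY}, and according to the preprint \cite{OAI} an associated K3 surface does not guarantee rationality.

The families in the second group come from twisted K3 surfaces whose Brauer class has order two or three. The next divisor whose very general member has a twisted K3 surface but no untwisted one is $\cC_{32}$ \cite{Huy}, where the class has order four. We show that the main theorem of \cite{AHTV} holds in this divisor too.

Each positive integer $\Delta\equiv5\pmod 8$ can be written uniquely as $\Delta=64k-3m^2$ with $k\in\bZ$ and $m\in\{1,3,\dots,15\}$. Consider the lattice
\[
K_\Delta:=\begin{array}{c|ccc}
 & h^2 & T & \Sigma\\ \hline
h^2 & 3 & 11 & 0\\
T & 11 & 51 & m\\
\Sigma & 0 & m & 2k
\end{array}
\]
of discriminant $\Delta$. Let $\cC_{K_\Delta}\subset\cC_{32}$ be the locus where $K_\Delta$ embeds primitively in $A(X)$, preserving $h^2$.

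\begin{theo}\label{theo:main}
For all sufficiently large $\Delta\equiv5\pmod8$, the locus $\cC_{K_\Delta}$ is non-empty of pure codimension two in $\cC$, and every cubic fourfold in it is rational. The union of these loci is dense in $\cC_{32}$ in the Euclidean topology. No component of $\cC_{K_\Delta}$ lies in a divisor $\cC_d$ with $d\ne32$ and $d<3\Delta/32$.
\end{theo}

By the last assertion, all but finitely many of these loci are distinct from the examples listed above.

In \cite{Has99,AHTV,Has24} the cubic is fibered over $\bP^2$ in del Pezzo surfaces of degree eight or six, which are rational as soon as they have a point. Here the fibers have degree four, and such a surface need not be rational when it has a point. We use a section in a different way. It turns $X$ into a conic bundle over a threefold, and this threefold maps to a second plane, over which $X$ becomes a quadric surface bundle. That bundle turns out not to depend on the section. Its total space is fibered in quintic del Pezzo surfaces over a third plane, and so is rational. The idea of trading a quadric bundle for an equivalent one with rational total space appears, in a different setting, in \cite{BKK,Singh}.

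Section~\ref{sect:equation} gives an equation for the generic member of $\cC_{32}$, and Section~\ref{sect:fibration} produces the quartic del Pezzo fibration. Section~\ref{sect:conics} contains two results on quadratic forms over a conic, which we apply in Section~\ref{sect:rationality} to prove Theorem~\ref{theo:main}. Two genericity statements are checked by hand, on examples, in Section~\ref{sect:examples}.

\section{Pfaffians and cubic fourfolds of discriminant 32}
\label{sect:equation}

Let $P$ be a projective plane with coordinates $x_0,x_1,x_2$, and let $R_d$ be the space of forms of degree $d$ on $P$. We write $R_d(p)$ for the forms vanishing at a point $p$. The determinant of three linear forms is taken in the basis $x_0,x_1,x_2$. A functional $s\in R_2^\vee$ is identified with the symmetric matrix $(s(x_ix_j))$. We equip $\bC^3$ with its bilinear dot and cross products.

The construction depends on a symmetric bilinear map and a triple of conics:
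\[
\varphi\colon\Sym^2\bC^3\to R_1,\qquad n=(n_0,n_1,n_2)\in R_2^{\oplus3}.
\]
For $b_1,b_2\in\bC^3$ put $\varphi_{ij}=\varphi(b_i,b_j)$ and $u=b_1\times b_2$. The expressions
\[
g(u)=\varphi_{12}^2-\varphi_{11}\varphi_{22}\in R_2,\qquad
J(u)=\det(\varphi_{11},\varphi_{12},\varphi_{22})
\]
are invariant under $\mathrm{SL}_2$ acting on $(b_1,b_2)$. Hence they are polynomials in $u$, of degrees two and three. Define a cubic form on $R_2^\vee\oplus\bC^3$ by
\[
f_\varphi(s,u)=\det s+s(g(u))+J(u).
\]
Writing $s(n)=(s(n_0),s(n_1),s(n_2))$, we set
\[
X=X_{\varphi,n}=\{f_\varphi(s,s(n))=0\}\subset\bP(R_2^\vee)=\bP^5 .
\]
The plane $\Pi=\{s(n)=0\}$ meets $X$ in the cubic curve $\Gamma=\Pi\cap\{\det s=0\}$.

\begin{theo}\label{theo:equation}
For generic $(\varphi,n)$, the cubic $X_{\varphi,n}$ is smooth and contains a smooth surface $T$ with $T.h^2=11$ and $T^2=51$. The lattice $\langle h^2,T\rangle$ is primitive. These cubics fill out a dense open subset of $\cC_{32}$.
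\end{theo}

The proof needs three preliminary results. We assume throughout that $\varphi(b,b)\neq0$ for all $b\neq0$, as holds for generic $\varphi$. It follows that
\begin{equation}\label{eqn:bpf}
\dim\varphi(\Sym^2u^\perp)\ge2\qquad\text{for all }u\ne0,
\end{equation}
because every two-dimensional subspace of $\Sym^2u^\perp$ contains a non-zero square.

\begin{prop}\label{prop:smooth}
For generic $n$, both $X$ and $\Gamma$ are smooth, every $s\in\Gamma$ has rank two, and the conics $n_i$ have no common zero.
\end{prop}
\begin{proof}
Only the smoothness of $X$ needs an argument. For $u\neq0$ the conic $g(u)$ has rank at least two. Indeed, if the $\varphi_{ij}$ are independent it has rank three. Otherwise their unique relation is not a square, so we may choose $b_1,b_2$ with $\varphi_{12}=0$, and then $g(u)=-\varphi_{11}\varphi_{22}$ has rank two.

At a singular point of the sevenfold $\{f_\varphi=0\}\subset\bP^8$ we have $\adj(s)=-g(u)$. If $u=0$ then $s$ has rank at most one. If $u\neq0$ then $s$ is invertible, since an adjugate never has rank two, and $s$ is determined by $u$ up to sign. So the singular locus has dimension at most two. A generic $\bP^5\subset\bP^8$ is a graph $u=s(n)$, and Bertini's theorem applies.
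\end{proof}

Next we show that the cubic surfaces in $X$ containing $\Gamma$ carry natural Pfaffian representations. The use of their kernels below follows \cite{BD}. On $R_1\otimes\bC^3$ we have the skew form
\[
\hat\varphi(m\otimes b,\,m'\otimes b')=\det(\varphi(b,b'),m,m').
\]
For $u=b_1\times b_2\neq0$ let $W_u=R_1\otimes u^\perp$. Given two elements
\begin{equation}\label{eqn:M}
M=m_1\otimes b_1+m_2\otimes b_2,\qquad M'=m_1'\otimes b_1+m_2'\otimes b_2
\end{equation}
of $W_u$, put
\[
[M,M']=m_1m_2'-m_2m_1',\qquad
\omega_{s,u}(M,M')=s([M,M'])+\hat\varphi(M,M').
\]
These depend on $b_1,b_2$ only through $u$.

The Pfaffian of $\omega_{s,u}$ is $-f_\varphi(s,u)$. To see this, write $v^\wedge$ for the skew matrix of $\det(v,\cdot,\cdot)$. The matrix of $\omega_{s,u}$ is
\[
\begin{pmatrix}\varphi_{11}^\wedge & B\\ -B^t & \varphi_{22}^\wedge\end{pmatrix},
\qquad B=s+\varphi_{12}^\wedge .
\]
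Its Pfaffian is $-\det B+\varphi_{11}^tB\varphi_{22}$. Moreover $\det B=\det s+s(\varphi_{12}^2)$ and $\varphi_{11}^tB\varphi_{22}=s(\varphi_{11}\varphi_{22})-J(u)$.

The blow-up $\tilde\bP^5$ of $\bP^5$ along $\Pi$ consists of the pairs $([s],[u])$ with $s(n)=\tau u$ for some scalar $\tau$. It is a $\bP^3$-bundle over the plane $\bP^2_u$. If $E$ is the exceptional divisor, the hyperplane class of $\bP^2_u$ pulls back to $h-E$. The spaces $W_u$ form a bundle $\cW$ with $c_1(\cW)=-3(h-E)$, and
\[
\omega=s([\cdot,\cdot])+\tau\hat\varphi
\]
is an $\cO(E)$-valued skew form on $\cW$. Its Pfaffian cuts out the smooth fourfold $\tilde X=\Bl_\Gamma(X)$. We also write $E$ for the exceptional divisor $\Gamma\times\bP^2_u$ of $\tilde X$, and $X_u$ for the cubic surface in $\tilde X$ over $[u]$.

\begin{prop}\label{prop:kernel}
The kernel of $\omega$ on $\tilde X$ is a rank-two subbundle $\cK\subset\cW|_{\tilde X}$ with $c_1(\cK^\vee)=3h-E$. A fiber of $\cK$ contains tensors of rank two if and only if it lies outside $E$. A tensor of rank two belongs to at most one fiber.
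\end{prop}
\begin{proof}
The Pfaffian vanishes doubly where the corank exceeds two. Since $\tilde X$ is smooth, the corank is two everywhere on it. The rank-four bundle $\cW/\cK$ has a non-degenerate $\cO(E)$-valued form, so $c_1(\cW/\cK)=2E$. This gives $c_1(\cK^\vee)$.

At a point of $E$ the fiber is $\ker(s)\otimes u^\perp$, which consists of tensors of rank at most one. Outside $E$, suppose that $0\ne m\otimes b$ is in the kernel. Pairing it with $R_1\otimes b$ shows that $m$ is proportional to $\varphi(b,b)$. A two-dimensional space of tensors of rank at most one has either $b$ fixed or $m$ fixed. The first case is now impossible, and the second contradicts \eqref{eqn:bpf}.

Finally, a tensor $M$ of rank two in the kernel determines $[u]$. Write it as in \eqref{eqn:M}, scale $s$ so that $s(n)=b_1\times b_2$, and let $p=\{m_1=m_2=0\}$. The equations $\omega_{s,u}(M,\cdot)=0$ prescribe $s$ on $R_2(p)$. This space and the $n_i$ span $R_2$, so $s$ is determined.
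\end{proof}

The linear forms $\eta\in(R_1\otimes\bC^3)^\vee$ give sections generating $\cK^\vee$. We always take $\eta$ to be non-degenerate as a pairing between $R_1$ and $\bC^3$.

\begin{prop}\label{prop:T}
For generic $\eta$, the zero locus $\tilde T\subset\tilde X$ of this section maps isomorphically to a smooth surface $T\subset X$ with $T.h^2=11$ and $T^2=51$. For some $a\in\bQ$ we have
\begin{equation}\label{eqn:c2}
c_2(\cK^\vee)=[T]+aEh+E^2\quad\text{in }H^4(\tilde X,\bQ),
\end{equation}
where $[T]$ is pulled back from $X$.
\end{prop}
\begin{proof}
The surface $\tilde T$ is smooth by Bertini's theorem. On $\{s\}\times\bP^2_u\subset E$, the section vanishes at the single reduced point where $u^\perp$ is the kernel of $\eta(\ker(s)\otimes\cdot)$. Hence $\tilde T$ embeds in $X$, and $E$ cuts out $\Gamma$ on it. Since $K_{\tilde X}=-3h+2E$, adjunction gives $K_T=\Gamma$. As $\Gamma$ is a smooth plane cubic, $K_T^2=0$ and $h.K_T=3$.

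On $\tilde\bP^5$ there is an exact sequence
\begin{equation}\label{eqn:res}
0\to\cW(-E)\xrightarrow{\ \omega\ }\cW^\vee\to\cK^\vee\to0 .
\end{equation}
So on a smooth fiber $X_u$, the bundle $\cK^\vee$ has $c_1=2h$ and $\chi=6$. Riemann--Roch then gives $c_2=5$. Thus $5=(h-\Gamma)^2=\deg T-6$ on $T$.

Now twist \eqref{eqn:res} by $E-3h$. The first two terms restrict to $\cO(-3)^6$ and $\cO(-2)^6$ on the fibers $\bP^3$, so $\chi(\cK)=0$. Also $\chi(\det\cK)=\chi(\cO_X(-3))=1$. The Koszul complex gives $\chi(\cO_T)=2$, and Noether's formula gives $c_2(T)=24$. By \cite[\S4.1]{Has00},
\[
T^2=6\deg T+3h.K_T+K_T^2-c_2(T)=66+9-24=51 .
\]

The group $H^4(\tilde X,\bQ)$ is spanned by $H^4(X,\bQ)$, $Eh$ and $E^2$. The class $Eh$ is orthogonal to itself and to $H^4(X,\bQ)$, while $Eh.E^2=3=Eh.\tilde T$. This proves \eqref{eqn:c2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:equation}]
The lattice $\langle h^2,T\rangle$ has discriminant $32$. No smooth cubic has discriminant $2$, so $X\in\cC_8\cup\cC_{32}$.

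Consider the map $(\varphi,\sigma)\mapsto f_\varphi\circ\sigma$, where $\sigma\colon\bC^6\to R_2^\vee\oplus\bC^3$ is linear. It takes values in the $56$-dimensional space of cubic forms, and its generic value is projectively equivalent to a generic $X_{\varphi,n}$. In Section~\ref{sect:examples} we exhibit a point where its differential has rank at least $55$. So the cubics $X_{\varphi,n}$ are dense in one of the irreducible divisors $\cC_8$ and $\cC_{32}$.

Suppose it is $\cC_8$. Then a very general $X$ contains a plane $\Pi'$, with $A(X)=\langle h^2,\Pi'\rangle$ and $\Pi'^2=3$. The sublattice $\langle h^2,T\rangle$ has index two and $\deg T=11$, which forces $T=3h^2+2\Pi'$. Thus $T.\Pi'=9$. The plane $\Pi'$ meets $\Gamma$ in a finite set, so $Eh$ vanishes on its proper transform $\tilde\Pi'$. By \eqref{eqn:c2},
\[
(c_1^2-c_2)(\cK^\vee).\tilde\Pi'=(9h^2-T).\Pi'=0 .
\]
The left side is the cube of the hyperplane class of $\bP(R_1\otimes\bC^3)$ on the threefold $\bP(\cK|_{\tilde\Pi'})$. It is positive, because this threefold maps birationally to its image by Proposition~\ref{prop:kernel}. This is a contradiction.

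Hence the divisor is $\cC_{32}$, and $A(X)=\langle h^2,T\rangle$ for very general $X$. Primitivity is a topological condition, so it holds throughout the family.
\end{proof}

\section{The quartic del Pezzo fibration}
\label{sect:fibration}

Let $N\simeq\bP^2$ be the net of conics $q=c\cdot n$, $c\in\bC^3$. The conics in $N$ through a point $p\in P$ form a pencil $N_p$. Let $\cE$ be the rank-six bundle on $P$ with fibers $\cE_p=R_1(p)\otimes\bC^3$.

Each $q=c\cdot n$ vanishing at $p$ defines a quadratic form on $\cE_p$, as follows. Choose a basis $m_1,m_2$ of $R_1(p)$ and write
\begin{equation}\label{eqn:q}
q=m_1m_2'-m_2m_1'.
\end{equation}
For arbitrary $b_1,b_2\in\bC^3$, define $M\in\cE_p$ and $M'$ by \eqref{eqn:M}, and set
\[
Q_{p,q}(M)=c\cdot(b_1\times b_2)+\hat\varphi(M,M').
\]
Another choice of $m_1',m_2'$ changes $M'$ by a multiple of $M$, so $Q_{p,q}$ is well defined and linear in $q$. The product $Q_{p,q}(M)\,m_1\wedge m_2$ is independent of the basis. Intrinsically, then, $Q_{p,q}$ takes values in the fiber of $\cO_P(-1)$. If $u=b_1\times b_2\neq0$, we have
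\begin{equation}\label{eqn:Qomega}
Q_{p,q}(M)=\omega_{s,u}(M,M')\qquad\text{for every $s$ with }s(n)=u .
\end{equation}
Let $V_p\subset\bP(\cE_p)$ be the base locus of the quadrics $Q_{p,q}$, $q\in N_p$, and let $Y_p=V_p\cap\{\eta=0\}$. These are the fibers of families $V\to P$ and $Y\to P$.

\begin{theo}\label{theo:fibration}
For generic $(\varphi,n)$ and generic $\eta$, the generic fiber of $Y\to P$ is a smooth quartic del Pezzo surface whose function field is $\bC(X)$. The image in $X$ of a general fiber has class
\[
S=7h^2-T .
\]
If some $\Sigma\in A(X)$ has odd intersection with $S$, then the generic fiber has a zero-cycle of odd degree.
\end{theo}

We first describe the tensors of rank one in $V_p$.

\begin{prop}\label{prop:Vp}
For generic $(\varphi,n,p)$, the variety $V_p$ is a smooth complete intersection of two quadrics. Its intersection with the Segre threefold $\{b_1\times b_2=0\}$ is a generically reduced curve, made up of three conics and the sextic
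\[
D=\{[\varphi(b,b)\otimes b] : \varphi(b,b)\in R_1(p)\}.
\]
\end{prop}
\begin{proof}
A tensor of rank one has the form $M=m\otimes b$ with $m=t_1m_1+t_2m_2$. Putting $m^q=t_1m_1'+t_2m_2'$, we get
\[
Q_{p,q}(M)=\det(\varphi(b,b),m,m^q).
\]
Let $q,q'$ span $N_p$. In Section~\ref{sect:examples} we verify the following open conditions in an example: $V_p$ is smooth of dimension three; the binary cubic $\det(m,m^q,m^{q'})$ has three distinct roots; and at each root the three linear forms span a two-dimensional space.

Granting this, $M$ lies in $V_p$ in exactly two cases. Either $\varphi(b,b)$ is proportional to $m$, or $[t_1:t_2]$ is a root and $\varphi(b,b)$ lies in the corresponding span. For generic $\varphi$, the four resulting conics in the plane of $b$'s are smooth. We obtain $D$ and three conics. Their degrees add up to $12=2\cdot2\cdot3$, so each has multiplicity one.
\end{proof}

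\begin{proof}[Proof of Theorem~\ref{theo:fibration}]
Given $M\in\cE_p$, consider the following equations for $s\in R_2^\vee$:
\begin{equation}\label{eqn:s}
s(n)=b_1\times b_2,\qquad
s(m_1m_2'-m_2m_1')=-\hat\varphi(M,M')\ \text{ for all }m_1',m_2'\in R_1 .
\end{equation}
They prescribe $s$ on the span of the $n_i$ and on $R_2(p)$. These two spaces span $R_2$, and the prescriptions agree on their intersection exactly when $[M]\in V_p$. In that case there is a unique solution $s_M$, whose coordinates are quadratic forms in $M$.

When $M$ has rank two, the second condition in \eqref{eqn:s} says that $M\in\ker\omega_{s,u}$ for $u=b_1\times b_2$. So $M\mapsto s_M$ identifies the rank-two loci in $V$ and in $\bP(\cK)$. The hyperplane section $\{\eta=0\}$ of $\bP(\cK)$ is the blow-up of $\tilde X$ along $\tilde T$. Together with Proposition~\ref{prop:Vp} and Bertini's theorem, this proves the first assertion.

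Fix a general $p$. By Proposition~\ref{prop:Vp}, the three coordinates of $b_1\times b_2$ cut out twelve reduced points of $Y_p$, six of them on $D$. These coordinates are linear combinations of those of $s_M$. For $M=m\otimes b$, equations \eqref{eqn:s} show that $s_M=0$ if and only if $\varphi(b,b)$ is proportional to $m$. So the base scheme of $s_M$ consists of the six reduced points on $D$.

Let $\tilde Y_p$ be the blow-up of all twelve points. Let $\xi$ be the hyperplane class of $Y_p$, let $e$ be the sum of the six exceptional curves over $D$, and let $e'$ be the sum of the other six. We obtain a morphism
\[
j=([s_M],[b_1\times b_2])\colon\tilde Y_p\to\tilde X,\qquad
j^*h=2\xi-e,\qquad j^*E=e' .
\]
Hence $S.h^2=16-6=10$. The tautological bundle $\cO(-\xi)$ is a subbundle of $j^*\cK$, so
\[
j^*c_2(\cK^\vee)=\xi.\bigl(3(2\xi-e)-e'-\xi\bigr)=20 .
\]
By \eqref{eqn:c2} this number equals $S.T+e'^2=S.T-6$. Thus $S.T=26$. The class $7h^2-T$ has the same intersection numbers with $h^2$ and $T$. It therefore equals $S$ for very general $X$, and by continuity throughout the family.

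The integral Hodge conjecture is true for cubic fourfolds \cite[Thm.~1.4]{Voisin}, so any $\Sigma\in A(X)$ is the class of a cycle. Over a dense open subset of $P$ the surfaces $\tilde Y_p$ form a smooth projective family mapping to $X$. Pulling the cycle back gives a zero-cycle of degree $\Sigma.S$ on its generic fiber, and hence on that of $Y$.
\end{proof}

\section{Quadratic forms over a conic}
\label{sect:conics}

Let $F$ be a field of characteristic zero and $C\subset\bP^2_F$ a smooth conic with no $F$-point. Then every line bundle on $C$ has even degree, and $\cO_C(1)$ has degree two.

Call a vector bundle $\cE$ on $C$ \emph{pure} if over $\bar F$ it has the form $W\otimes\cO_{\bP^1}(-1)$ for a vector space $W$. A pure bundle has even rank. Any non-zero map $\cE\to\cO_C$ is surjective, since its image has even degree at least $-1$. Over $\bar F$ such a map is given by a surjection $W\to H^0(\cO_{\bP^1}(1))$.

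Let $Q$ be a quadratic form on a pure bundle $\cE$ with values in $\cO_C(-1)$. Over $\bar F$ it is just a quadratic form on $W$. The subbundles of $\cE$ isomorphic to $\cO_{\bP^1}(-1)$ are parametrized by an $F$-form of $\bP(W)$. The isotropic ones make up a twisted quadric, which we denote by $I(\cE,Q)$.

The next statement is a geometric form of a theorem of Dejaiffe \cite{Dej} and Parimala, Sridharan and Suresh \cite{PSS} on skew-hermitian forms over quaternion algebras; see also \cite{MT}. We include a proof by the classical reflection argument of Cassels.

\begin{prop}\label{prop:isotropic}
If $Q$ is isotropic over the function field $F(C)$, then $\cE$ has a totally isotropic pure subbundle $\cU$ of rank two.
\end{prop}
\begin{proof}
Choose a non-zero $v\in H^0(\cE(d))$ with $Q(v)=0$ and $d\geq1$ minimal. Suppose $d\ge2$. A non-zero linear form $x$ cuts out a single closed point of $C$. Choose $r\in H^0(\cO_C(d-1))$ not vanishing there. Since $H^1(\cE)=0$, we can write
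\[
v=rv_0+xv_1,\qquad v_0\in H^0(\cE(1)),\quad v_1\in H^0(\cE(d-1)).
\]
The linear form $Q(v_0)$ vanishes where $x$ does, so $Q(v_0)=\lambda x$ with $\lambda\in F$. If $\lambda=0$, then minimality gives $v_0=0$, and $v_1$ contradicts minimality. So $\lambda\ne0$.

Let $\langle\cdot,\cdot\rangle$ be the polar form, normalized by $\langle v,v\rangle=2Q(v)$. The equation $Q(v)=0$ reads
\[
r\bigl(\lambda r+\langle v_0,v_1\rangle\bigr)+xQ(v_1)=0 .
\]
Hence $\lambda r+\langle v_0,v_1\rangle=xk$ and $Q(v_1)=-rk$ for some $k\in H^0(\cO_C(d-2))$. Then
\[
Q(\lambda v_1-kv_0)=\lambda k\bigl(-\lambda r-\langle v_0,v_1\rangle+xk\bigr)=0 .
\]
The section $\lambda v_1-kv_0$ of $\cE(d-1)$ is non-zero, since otherwise $v$ would be a multiple of the anisotropic vector $v_0$. This contradicts minimality.

Thus $d=1$, and over $\bar F$ the section $v$ is a vector in $W$ depending linearly on the coordinates of $\bP^1$. Its two coefficients span a totally isotropic subspace. This subspace gives the smallest pure subbundle containing $v$, which is therefore defined over $F$. Its rank is even, so equals two.
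\end{proof}

Now let $\cE$ be pure of rank six and let $\eta\colon\cE\to\cO_C$ be non-zero. The kernel $W_0$ of $W\to H^0(\cO_{\bP^1}(1))$ defines the largest pure subbundle $\cE_0\subset\ker\eta$. It has rank four.

\begin{prop}\label{prop:switch}
Suppose that $Q|_{\ker\eta}$ is non-degenerate over $F(C)$, and that $\eta$ does not vanish on some totally isotropic pure subbundle $\cU$ of rank two. Then over $F(C)$, the form $Q|_{\ker\eta}$ is the orthogonal sum of a hyperbolic plane and a ternary form. The function field of the conic defined by this ternary form is $F$-isomorphic to that of the quadric surface $I(\cE_0,Q)$.
\end{prop}
\begin{proof}
The map $\eta|_\cU$ is surjective, so the two-dimensional subspace of $W$ defining $\cU$ is complementary to $W_0$. Thus
\[
\cE=\cE_0\oplus\cU,\qquad\ker\eta=\cE_0\oplus\cL,\qquad \cL:=\ker(\eta|_\cU)\simeq\cO_C(-1).
\]
The line bundle $\cL$ is isotropic, so a hyperbolic plane splits off. By Witt cancellation, the ternary form is isometric to the generic fiber of $\cL^\perp/\cL$, where the orthogonal is taken in $\ker\eta$.

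Pairing with $\cL$ gives a map $\cE_0\to\cO_C$. It is non-zero by non-degeneracy, hence surjective. Its kernel $\cT$ is isometric to $\cL^\perp/\cL$. Over $\bar F$ this map is a surjection $W_0\to H^0(\cO_{\bP^1}(1))$, so the planes $\bP(\cT_p)\subset\bP(W_0)$ form a pencil, parametrized isomorphically by $p\in C$. The conic in question is the generic section of $I(\cE_0,Q)$ by this pencil. It is smooth, so $I(\cE_0,Q)$ is integral and has the same function field.
\end{proof}

\section{Rationality of the cubic fourfolds}
\label{sect:rationality}

We return to the notation of Section~\ref{sect:fibration}, with $(\varphi,n)$ generic. Let $q\in N$ define a smooth conic $C_q$, and write $q$ as in \eqref{eqn:q}. The points of $C_q$ are the common zeros of $\lambda m_1+\mu m_1'$ and $\lambda m_2+\mu m_2'$, for $[\lambda:\mu]\in\bP^1$. Hence
\[
(b_1,b_2)\mapsto\lambda M+\mu M'
\]
is an isomorphism $\bC^6\otimes\cO_{\bP^1}(-1)\to\cE|_{C_q}$. In particular $\cE|_{C_q}$ is pure, and the $Q_{p,q}$ give an $\cO_{C_q}(-1)$-valued form $Q$ on it. The subbundle given by $(b_1,b_2)$ sweeps out the space $\Lambda=\langle M,M'\rangle$. It is isotropic if and only if $Q_{p,q}(M)=0$, and it lies in $\ker\eta$ if and only if $\eta(\Lambda)=0$.

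Let $N^\circ\subset N$ be the open set where $C_q$ is smooth and $Q$ is non-degenerate. It is non-empty by Proposition~\ref{prop:Vp}. Let
\[
I_\eta\to N^\circ
\]
be the family of quadrics $I(\cE_0,Q)$, parametrizing the isotropic subbundles $\cO_{\bP^1}(-1)\subset\ker\eta|_{C_q}$.

\begin{prop}\label{prop:dP5}
For generic $\eta$, the variety $I_\eta$ is an irreducible rational fourfold.
\end{prop}
\begin{proof}
Being non-degenerate, $\eta$ is non-zero on every $\cE_p$. So $\cE_0$ has rank four on every $C_q$. A non-degenerate form of rank six cannot vanish on a four-dimensional subspace, so $I_\eta$ is a flat family of quadric surfaces. By Theorem~\ref{theo:fibration}, $Q|_{\ker\eta}$ has rank five for generic $(p,q)$, so the generic quadric surface has rank at least three. Thus $I_\eta$ is irreducible of dimension four.

For $u\neq0$, let $G_u\subset\Gr(2,W_u)$ be the locus of subspaces isotropic for all $\omega_{s,u}$ with $s(n)=u$. These forms span a four-dimensional space, whose Pfaffian locus is the cubic surface $X_u$. Take $u$ general, so that $X_u$ is smooth. We claim that $G_u$ is a transverse linear section of the Grassmannian, and hence a smooth connected fourfold. If transversality failed at $\Lambda$, then $\Lambda$ would be the kernel of a form in $X_u$. The differential of the Pfaffian at that form is restriction to $\Lambda$. It would vanish on the whole four-dimensional space, and $X_u$ would be singular.

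Let $\Lambda=\langle M,M'\rangle\in G_u$. Then $s([M,M'])$ is constant on the affine space $\{s(n)=u\}$, so $q=[M,M']$ is a linear combination of the $n_i$. Let $G_u^\circ$ be the open set where $q\in N^\circ$. By \eqref{eqn:Qomega} and the discussion above, the points of $G_u^\circ$ correspond to the isotropic subbundles of $\cE|_{C_q}$, $q\in N^\circ$, for which $b_1\times b_2$ is a non-zero multiple of $u$. The subbundle determines both $\Lambda$ and $[u]$.

We check that $G_u^\circ$ is non-empty. Fix a general $p$ and a general $q\in N_p$. By Proposition~\ref{prop:Vp}, the form $Q_{p,q}$ does not vanish on the Segre threefold. So for general $u$ it does not vanish on the smooth quadric surface of rank-one tensors in $\bP(R_1(p)\otimes u^\perp)=\bP^3$. It therefore has a zero of rank two in this $\bP^3$, as required.

The locus $Z_u=G_u\cap\Gr(2,W_u\cap\ker\eta)$ is the zero scheme of a general section of a globally generated rank-two bundle on $G_u$. It is a smooth surface, and $Z_u\cap G_u^\circ$ is dense in it. As a transverse section of $\Gr(2,5)$ by four hyperplanes, $Z_u$ is a quintic del Pezzo surface. Such surfaces are rational over any field \cite{SD,SB}. So for generic $\eta$, the $Z_u$ form a rational fourfold $Z$ over an open subset of $\bP^2_u$. We have constructed an injective morphism from a dense open subset of $Z$ to $I_\eta$. By dimension, it is birational.
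\end{proof}

\begin{theo}\label{theo:section}
There is a dense open set of pairs $(\varphi,n)$ with the following property. If the generic fiber of $Y\to P$ has a zero-cycle of odd degree, for instance if $Y\to P$ has a rational section, then $X_{\varphi,n}$ is rational.
\end{theo}
\begin{proof}
The incidence threefold $\{(p,q):q(p)=0\}\subset P\times N$ is a $\bP^1$-bundle over $P$ and a conic bundle over $N$. Put $F=\bC(N)$ and let $C$ be the generic conic, so that
\[
F(C)=\bC(P)(t),
\]
where $t$ is a coordinate on the pencil $N_p$. The Picard group of the threefold is generated by the two hyperplane classes, which have degrees two and zero on $C$. So $C$ has no $F$-point. The generic fiber of the quadratic bundle $(\cE|_C,Q)$ is the form $Q_1+tQ_2$, where $Q_1,Q_2$ define $V$ over $\bC(P)$.

By hypothesis, $Q_1$ and $Q_2$ have a common zero over an extension of $\bC(P)$ of odd degree. Springer's theorem says that anisotropic forms remain anisotropic over extensions of odd degree \cite[\S18]{EKM}. So $Q_1+tQ_2$ is isotropic, and Proposition~\ref{prop:isotropic} gives a totally isotropic pure subbundle $\cU\subset\cE|_C$ of rank two.

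The linear forms $\eta$ vanishing on $\cU$ form a proper subspace. We now choose $\eta$ afresh, outside this subspace and generic enough for Theorem~\ref{theo:fibration} and Proposition~\ref{prop:dP5}. By Proposition~\ref{prop:switch}, the restriction of $Q_1+tQ_2$ to $\ker\eta$ is isotropic. The Amer--Brumer theorem says that two quadratic forms over a field have a non-trivial common zero if and only if the generic member of their pencil is isotropic \cite[\S17]{EKM}. Hence the generic fiber of the new $Y$ has a $\bC(P)$-point.

Take coordinates $z_0,\dots,z_4$ on $\ker\eta$ in which this point is $[1:0:0:0:0]$. Then $Q_i|_{\ker\eta}=z_0l_i+r_i$, where $l_i$ and $r_i$ are linear and quadratic forms in $z_1,\dots,z_4$. The forms $l_1,l_2$ are independent by smoothness. The formulas $t=-l_1/l_2$ and $z_0=-r_2/l_2$ identify the function field of the del Pezzo surface with that of the smooth conic
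\[
l_1+tl_2=r_1+tr_2=0
\]
over $\bC(P)(t)$. This is the conic obtained from $Q|_{\ker\eta}$ by splitting off a hyperbolic plane. Theorem~\ref{theo:fibration} and Proposition~\ref{prop:switch} now give
\[
\bC(X)\simeq F\bigl(I(\cE_0,Q)\bigr)=\bC(I_\eta),
\]
which is purely transcendental by Proposition~\ref{prop:dP5}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The remaining argument follows the pattern of \cite[\S4]{Has99} and \cite[\S4]{AHTV}. By Theorems~\ref{theo:equation}, \ref{theo:fibration} and \ref{theo:section}, there is a dense open set $U\subset\cC_{32}$ whose members are rational whenever $\Sigma.(h^2+T)$ is odd for some $\Sigma\in A(X)$. Writing $\alpha=\Sigma.h^2$ and $\beta=\Sigma.T$, we have
\begin{equation}\label{eqn:parity}
\det\langle h^2,T,\Sigma\rangle=32\Sigma^2-51\alpha^2+22\alpha\beta-3\beta^2\equiv\alpha+\beta\pmod2 .
\end{equation}
Since $\langle h^2,T\rangle$ is primitive, any $X\in U$ for which $A(X)$ has rank three and odd discriminant is rational.

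Let $L$ be the unimodular lattice underlying $H^4(X,\bZ)$; the orthogonal complement of $h^2$ is even. The positive definite rank-three sublattices of odd discriminant containing $\langle h^2,T\rangle$ are all of the form $K_\Delta$. Indeed, as $3$ and $11$ are coprime, the third generator $\Sigma$ can be chosen with $\Sigma.h^2=0$. Adding $3T-11h^2$ changes $\Sigma.T$ by $32$, and we may also change the sign of $\Sigma$.

Conversely, each $K_\Delta$ embeds primitively in $L$. The lattice $\langle h^2,T\rangle^\perp$ is even and indefinite of rank $21$, and its discriminant group has at most two generators. So it contains a hyperbolic plane \cite[Cor.~1.13.5]{Nik}, with standard basis $v,w$. By unimodularity there is a class $\Sigma_0$ orthogonal to $h^2,v,w$ with $\Sigma_0.T=m$. Take
\[
\Sigma=\Sigma_0+v+(k-\tfrac12\Sigma_0^2)w .
\]
The resulting embedding is primitive because $\Sigma.w=1$.

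For coprime integers $x,y$, the sublattice $\langle h^2,xT+y\Sigma\rangle\subset K_\Delta$ has discriminant
\[
32x^2+6mxy+6ky^2=32\Bigl(x+\frac{3m}{32}y\Bigr)^2+\frac{3\Delta}{32}y^2 .
\]
This is either $32$ or at least $3\Delta/32$. The period map of $\cC$ is an open immersion \cite{Voisin86,Has00} whose image omits exactly the divisors of discriminants $2$ and $6$ \cite{Laza,Loo}. So for $\Delta>64$ the locus $\cC_{K_\Delta}$ is non-empty of pure codimension two, and a very general member of each component has $A(X)\simeq K_\Delta$. This also proves the last assertion of the theorem.

In particular, different values of $\Delta$ give different components. The complement of $U$ in $\cC_{32}$ contains only finitely many divisors. So for large $\Delta$ every component of $\cC_{K_\Delta}$ meets $U$, and its very general member is rational. In a smooth projective family the rational fibers lie over a countable union of closed subsets \cite{KT}. Hence every member of $\cC_{K_\Delta}$ is rational.

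It remains to prove density. Take a non-empty open subset of the period domain of $\langle h^2,T\rangle^\perp$. The real vectors orthogonal to at least one of its points contain a non-empty open cone in $\langle h^2,T\rangle^\perp\otimes\bR$. The projections of the classes $\Sigma\in L$ with $\Sigma.(h^2+T)$ odd contain a translate of a full lattice, so one of them lies in this cone. That class is of type $(2,2)$ at some point of the open set. By \eqref{eqn:parity}, the saturation of $\langle h^2,T,\Sigma\rangle$ is then some $K_\Delta$. So $\bigcup\cC_{K_\Delta}$ is dense, and it remains dense after finitely many of the loci are removed.
\end{proof}

\begin{rema}
Two questions remain open. First, the proof gives no explicit bound on the finitely many excluded values of $\Delta$; for that one would need to identify the divisors in $\cC_{32}\setminus U$. Second, some members of $\cC_{32}$ have an associated K3 surface but no Hodge class meeting $S$ in odd degree. An example is given by the Gram matrix of the introduction with $m=0$ and $k\equiv1\pmod3$ prime. We do not know whether all such cubics are rational, as their analogues in $\cC_8$ are \cite{Singh}.
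\end{rema}

\section{Two explicit examples}
\label{sect:examples}

We first verify the rank statement used in the proof of Theorem~\ref{theo:equation}. Throughout, $\{i,j,k\}=\{0,1,2\}$. Let $l_0,l_1,l_2$ be the coordinates on $\bC^3$ and take $\varphi(b,b)=\sum l_i(b)^2x_i$. With $a_i=s(x_i^2)$ and $y_i=s(x_jx_k)$, we find
\[
f_\varphi=a_0a_1a_2+2y_0y_1y_2-\sum a_iy_i^2-\sum y_iu_i^2-u_0u_1u_2 .
\]
Let $\sigma$ be the inclusion of $\{a_0=a_1=a_2=0\}$. Varying $\sigma$ gives all cubics in the ideal of $\bC[y,u]$ generated by the nine restricted partial derivatives. Modulo this ideal,
\[
y_i^2\equiv0,\qquad u_i^2\equiv2y_jy_k,\qquad u_ju_k\equiv-2y_iu_i .
\]
So every cubic reduces to a combination of $y_0y_1y_2$ and monomials of the forms $y_jy_ku_j$ and $y_jy_ku_i$. Moreover,
\[
2y_jy_ku_j\equiv u_i^2u_j\equiv-2y_ku_ku_i\equiv4y_jy_ku_j,
\qquad 2y_jy_ku_i\equiv u_i^3 .
\]
Thus the quotient is spanned in degree three by $y_0y_1y_2,u_0^3,u_1^3,u_2^3$.

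Now vary $\varphi$, replacing $l_i^2$ by $l_i^2+\epsilon l_jl_k$. This changes $g(u)$ only in the coefficient of $x_i^2$, which does not contribute on $a_i=0$. It changes $J(u)$ by $\epsilon$ times the determinant of the binary quadratic forms $l_jl_k,l_j^2,l_k^2$ on $u^\perp$, which is a non-zero multiple of $u_i^3$. So the cokernel of the differential is spanned by $y_0y_1y_2$, and the rank is at least $55$.

\medskip

We turn to the open conditions used in Proposition~\ref{prop:Vp}. Take $p=[0:0:1]$ and $(m_1,m_2)=(x_0,x_1)$. Let $n_2$ be generic, and put
\[
q=n_0=x_0x_2-x_1^2,\qquad q'=n_1=x_0^2-x_1x_2 .
\]
For $(m_1',m_2')$ we may take $(x_1,x_2)$ and $(x_2,x_0)$ respectively. Then
\[
m=t_1x_0+t_2x_1,\qquad m^q=t_1x_1+t_2x_2,\qquad m^{q'}=t_1x_2+t_2x_0 .
\]
Their determinant is $t_1^3+t_2^3$, and $m,m^q$ are always independent.

Write $\varphi=\sum\varphi^ix_i$ and $u=b_1\times b_2$. The two quadrics defining $V_p$ are
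\begin{align*}
Q_{p,q}&=u_0+\varphi^2(b_1,b_1)-\varphi^1(b_1,b_2)+\varphi^0(b_2,b_2),\\
Q_{p,q'}&=u_1-\varphi^1(b_1,b_1)+\varphi^0(b_1,b_2)-\varphi^2(b_2,b_2).
\end{align*}
We must show that, for some $\varphi$, the discriminant of their pencil has six distinct roots. After replacing $\varphi$ by a large multiple, it is enough to do this with the terms $u_0,u_1$ omitted. Take the $\varphi^i$ diagonal. The pencil is then an orthogonal sum of three binary pencils
\[
\lambda(\gamma v^2-\beta vw+\alpha w^2)+\mu(-\beta v^2+\alpha vw-\gamma w^2),
\]
with independent parameters $(\alpha,\beta,\gamma)$. At the three coordinate vectors, the discriminant of such a pencil is $\mu^2$, $\lambda^2$ and $4\lambda\mu$. So its two roots are generically distinct, and no root is common to all parameter values. Three general choices therefore give six distinct roots, and $V_p$ is smooth.

\end{document}
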